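\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{fact}{Fact}[section]
\newtheorem{thm}[fact]{Theorem}
\newtheorem{prop}[fact]{Proposition}
\newtheorem{cor}[fact]{Corollary}
\newtheorem{claim}[fact]{Claim}
\theoremstyle{definition}
\newtheorem{rem}[fact]{Remark}

\let\le\leqslant
\let\ge\geqslant
\newcommand{\GG}{\mathcal G}
\newcommand{\lin}[2]{\genfrac{\langle}{\rangle}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\df}{def}
\newcommand{\step}[1]{\medskip\textit{#1}\par\noindent}

\begin{document}

\title[The Three Cliques Theorem]{The Three Cliques Theorem and the extremal graphs for the clique density problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{extremal graph theory, clique density problem, flag complexes}
\subjclass[2020]{Primary 05C35, Secondary 05E45}

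\begin{abstract}
The clique density theorem bounds the number of $r$-cliques of a graph from below in terms of its numbers of vertices and edges.

We prove that for all $p<q<r$ the same complete multipartite graphs asymptotically minimise the number of $r$-cliques when the numbers of $p$-cliques and $q$-cliques are prescribed, with no restriction on the number of vertices if $p\ge2$. This describes, asymptotically, all triples of face numbers of flag complexes, and it gives the lower boundary of the joint density profile of any three cliques.

For $p=1$ and $q=2$ we also find all extremal graphs, for every number of vertices, every number of edges, and every $r$. This confirms conjectures of Liu, Pikhurko, and Staden and of Liu and Pikhurko.
\end{abstract}

\maketitle

\section{Introduction}

Write $k_r(G)$ for the number of $r$-cliques of a graph $G$. Let $T_j(n)$ be the complete $j$-partite graph on $n$ vertices whose classes are as equal as possible, and let $t_j(n)$ be its number of edges. By Tur\'an's theorem, an $n$-vertex graph $G$ with more than $t_{r-1}(n)$ edges has $k_r(G)>0$. Reiher's clique density theorem~\cite{Rei} says how large $k_r(G)$ has to be: asymptotically the minimum is attained by a complete multipartite graph with several equal classes and one smaller class.

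If such a graph has $s$ classes of size $a$ and one of size $\vartheta a$, where $0\le\vartheta\le 1$, then with $\omega=s+\vartheta$ it has $\lin{\omega}{r}a^r$ cliques of size $r$. Here
\[
\lin{\omega}{r}=\binom sr+\vartheta\binom s{r-1}
\]
is the piecewise linear interpolation of the binomial coefficients. The clique density theorem is thus a relation between $k_1$, $k_2$, and $k_r$. Our first aim is to show that the same relation holds between any three clique counts.

\begin{thm}[Three cliques theorem]\label{thm:three}
Let $1\le p<q<r$ be integers and let $a$ and $\omega$ be positive reals. If a graph $G$ satisfies
\[
k_p(G)\le\lin{\omega}{p}a^p\quad\text{and}\quad k_q(G)\ge\lin{\omega}{q}a^q,
\qquad\text{then}\qquad k_r(G)\ge\lin{\omega}{r}a^r.
\]
\end{thm}

\begin{rem}
(1) The graphs just described attain equality, so for each $\omega$ the bound is asymptotically sharp as $a\to\infty$. For $p\ge2$ the order of $G$ does not appear, and the statement has content for sparse graphs as well.

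(2) Apart from the Kruskal--Katona theorem there is, asymptotically, no other relation between three clique counts. Moreover, the least $K_r$-density that is compatible with given densities of $K_p$ and $K_q$ is attained by one of the above graphs together with isolated vertices. Both assertions are made precise in Corollary~\ref{cor:region}.
\end{rem}

Our second aim is to find all graphs that minimise $k_r$ exactly when the numbers of vertices and edges are given. We write $|G|$ for the order of $G$ and $\vee$ for the join, in which an integer $a\ge 0$ stands for an independent set of size $a$. A \emph{frame} of order $n$ is a triple $(A,a,b)$ such that $a\ge b\ge1$ are integers, $A$ is a possibly empty complete multipartite graph whose classes have size $a$ or $a+1$, and $|A|+a+b=n$. Its \emph{interval} consists of the numbers
\begin{equation}\label{eq:m}
e=e(A\vee a\vee b)-m,\qquad 0\le m\le a-b+1,
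\end{equation}
and for these we put
\[
h_r(n,e)=k_r(A\vee a\vee b)-m\,k_{r-2}(A).
\]
As we recall in Section~\ref{sec:multi}, for $n\ge 2$ the intervals cover $\bigl[0,\binom n2\bigr]$ and overlap only in their end points, where the two definitions of $h_r$ agree.

\begin{thm}\label{thm:ext}
Let $r\ge3$ and $t_{r-1}(n)<e\le\binom n2$. A graph $G$ with $n$ vertices and $e$ edges has the least possible number of $r$-cliques if and only if one of the following holds for some frame $(A,a,b)$ of order $n$ whose interval contains $e$.
\begin{enumerate}
\item[(I)] $G=A\vee J$ for a triangle-free graph $J$.
\item[(II)] $G$ arises from $A\vee a\vee b$ by deleting, for each vertex of the last class, some (possibly none) of its edges to one class of size $a$. This class may depend on the vertex.
\item[(III)] $r=3$, $b=1$, and $G$ arises from $A\vee(a+1)$ by inserting triangle-free graphs into classes of size $a+1$.
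\end{enumerate}
All these graphs have $h_r(n,e)$ cliques of size $r$.
\end{thm}

For $r=3$ this description was conjectured by Liu, Pikhurko, and Staden~\cite{LPS}, who denote the family by $\mathcal H_0^*\cup\mathcal H_2^*$. For $r\ge4$ and large $n$ it is the conjecture of Liu and Pikhurko~\cite{LP}, with the family $\mathcal H_1^*\cup\mathcal H_2^*$, which amends an earlier one of Pikhurko and Razborov~\cite{PR}. The value $h_r(n,e)$ is the one predicted by Lov\'asz and Simonovits~\cite{LS1}. We do not assume it, but obtain it in the same induction as the structure.

Let us place the two theorems in their historical context. Bollob\'as~\cite{Bol} found the best convex lower bound on one clique density in terms of another. The case $(p,q)=(1,2)$ of Theorem~\ref{thm:three} is due to Razborov~\cite{Raz} for $r=3$, after a partial result by Fisher~\cite{Fis}, to Nikiforov~\cite{Nik} for $r=4$, and to Reiher~\cite{Rei} in general. The case $p=1$ with arbitrary $q$ was recently settled by Ma, Wang, and Zhu~\cite{MWZ} and by Li, Liu, and Zhang~\cite{LLZ}. For $K_r$-free graphs Theorem~\ref{thm:three} reduces to the inequality of Fisher and Ryan~\cite{FR} (see also~\cite{SS}), whose exact form is Frohmader's theorem on flag complexes~\cite{Fro}.

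Lov\'asz and Simonovits~\cite{LS2} solved the exact problem when $n$ is large and $e$ is slightly larger than a Tur\'an number. Liu, Pikhurko, and Staden~\cite{LPS} proved Theorem~\ref{thm:ext} for $r=3$, large $n$, and edge density bounded away from $1$. Up to $o(n^2)$ edges the extremal graphs were described in~\cite{PR} for $r=3$ and by Kim, Liu, Pikhurko, and Sharifzadeh~\cite{KLPS} for all $r$.

Sections~\ref{sec:weight}--\ref{sec:three} prove Theorem~\ref{thm:three}, starting from Razborov's theorem. Sections~\ref{sec:multi}--\ref{sec:ext} prove Theorem~\ref{thm:ext}. They can be read independently and use no asymptotic result.

\section{Weighted graphs}\label{sec:weight}

We use the weighted graphs of~\cite{Nik,Rei}, except that the total weight is not normalised. So a \emph{weighted graph} $\GG$ consists of a finite set $V$, vertex weights $x_v\ge0$, and edge weights $a_{vw}\in[0,1]$, and
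\[
k_m(\GG)=\sum_{S\subseteq V,\ |S|=m}\ \prod_{v\in S}x_v\prod_{\{v,w\}\subseteq S}a_{vw}.
\]
Graphs are special weighted graphs. Conversely, random blow-ups of $\GG$ have $(k_m(\GG)+o(1))N^m$ cliques of size $m$, where $N\to\infty$ is the blow-up factor. \emph{Rescaling} means multiplying all vertex weights by the same positive number.

The \emph{link} $\GG_v$ has the vertex set $V\setminus\{v\}$, the vertex weights $a_{vw}x_w$, and the edge weights of $\GG$. Thus
\begin{equation}\label{eq:link}
\frac{\partial k_m(\GG)}{\partial x_v}=k_{m-1}(\GG_v)\qquad\text{and}\qquad\sum_vx_vk_{m-1}(\GG_v)=m\,k_m(\GG).
\end{equation}
Put $N_m(\GG)=(m!\,k_m(\GG))^{1/m}$. We need a strict form of the Kruskal--Katona inequality, which we prove by Keevash's argument~\cite{Kee}.

\begin{fact}\label{f:KK}
For $m\ge2$ we have $N_m(\GG)\le N_{m-1}(\GG)$, with strict inequality if $k_{m-1}(\GG)>0$.
\end{fact}

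\begin{proof}
By~\eqref{eq:link} and, if $m\ge3$, induction on $m$,
\[
N_m(\GG)^m=\sum_vx_vN_{m-1}(\GG_v)^{m-1}\le(m-2)!\sum_vx_vk_{m-2}(\GG_v)\,N_{m-1}(\GG_v).
\]
Whenever $x_vk_{m-2}(\GG_v)>0$ we have $N_{m-1}(\GG_v)<N_{m-1}(\GG)$. Now apply~\eqref{eq:link} again.
\end{proof}

For a positive integer $s$ and $\omega\in[s-1,s]$ we have
\begin{equation}\label{eq:piece}
\lin{\omega}{m}=\binom sm(1-m\tau),\qquad\text{where }\tau=1-\frac\omega s.
\end{equation}
The logarithmic derivative of $(1-m\tau)^{1/m}$ with respect to $\tau$ is $-1/(1-m\tau)$. Hence for $p<q$ the quotient $\lin{\omega}{q}^{1/q}/\lin{\omega}{p}^{1/p}$ increases strictly on $[q-1,\infty)$, from $0$ to $p!^{1/p}/q!^{1/q}$. By Fact~\ref{f:KK}, if $k_q(\GG)>0$, then there are unique $a>0$ and $\omega>q-1$ with
\[
k_p(\GG)=\lin{\omega}{p}a^p\qquad\text{and}\qquad k_q(\GG)=\lin{\omega}{q}a^q.
\]
We say that $(a,\omega)$ \emph{matches} $\GG$ at $p$ and $q$. For $p=q-1$ we denote this $\omega$ by $\omega_q(\GG)$. For $r\ge2$ consider the following statement.

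\smallskip
\noindent$(S_r)$\quad\emph{If $(a,\omega)$ matches a weighted graph $\GG$ at $r-1$ and $r$, then $k_{r+1}(\GG)\ge\lin{\omega}{r+1}a^{r+1}$.}
\smallskip

In other words, $\omega_r(\GG)>r$ implies $k_{r+1}(\GG)>0$ and $\omega_{r+1}(\GG)\ge\omega_r(\GG)$. The statement $(S_2)$ is Razborov's theorem~\cite{Raz} in its weighted form~\cite{Nik}.

\begin{claim}\label{c:chain}
Let $1\le p<q<r$ and $\omega>r-1$, and suppose that $(S_2),\dots,(S_{r-1})$ hold. Given $\GG$, put $\varrho_m=\bigl(k_m(\GG)/\lin{\omega}{m}\bigr)^{1/m}$. Then $\varrho_p\le\varrho_q$ implies $\varrho_q\le\varrho_r$, and $\varrho_p<\varrho_q$ implies $\varrho_q<\varrho_r$.
\end{claim}

\begin{proof}
We may assume $k_q(\GG)>0$. If $\varrho_p\le\varrho_q$, then $\varrho_{m-1}\le\varrho_m$ for some $m\in(p,q]$, which means $\omega_m(\GG)\ge\omega$. It follows that $\omega\le\omega_m(\GG)\le\dots\le\omega_r(\GG)$, and so $\varrho_m\le\dots\le\varrho_r$. The strict version is proved in the same way.
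\end{proof}

As Theorem~\ref{thm:three} is trivial for $\omega\le r-1$, it remains to prove $(S_r)$ for $r\ge3$.

\section{Analytical tools}\label{sec:ana}

Fix $r\ge3$. Define a function $F$ by
\[
F\left(\lin{\omega}{r-1}a^{r-1},\lin{\omega}{r}a^r\right)=\lin{\omega}{r+1}a^{r+1}\qquad(a>0,\ \omega>r-1)
\]
and $F(\cdot,0)=0$. Fact~\ref{f:KK} yields $F(y,z)=O(z^{(r+1)/r})$. Therefore
\[
D(\GG)=F\bigl(k_{r-1}(\GG),k_r(\GG)\bigr)-k_{r+1}(\GG)
\]
depends continuously on the weights of $\GG$. It is homogeneous of degree $r+1$ under rescaling, and $(S_r)$ says that $D\le0$. For an integer $s\ge r$ we set
\begin{equation}\label{eq:ab}
u=s-r+1,\qquad\alpha=\frac{2u}r,\qquad\beta=\frac{u(u+1)}{r(r-1)}.
\end{equation}

\begin{claim}\label{c:tangent}
Let $\omega>r$, $s=\lfloor\omega\rfloor$, $y=\lin{\omega}{r-1}$, and $z=\lin{\omega}{r}$. Then, as $(\eta,\zeta)\to(0,0)$,
\[
F(y+\eta,z+\zeta)\ge F(y,z)+\alpha\zeta-\beta\eta-o(|\eta|+|\zeta|).
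\]
\end{claim}

\begin{proof}
For $s<\omega<s+1$ the graph of $F$ is parametrised by the coefficients of $t^{r-1}$, $t^r$, and $t^{r+1}$ in $(1+at)^s(1+bt)$, where $0<b<a$. The derivatives of this polynomial with respect to $a$ and $b$ are linear combinations of $t(1+at)^{s-1}$ and $t^2(1+at)^{s-1}$. Since
\[
\binom{s-1}{m}-\alpha\binom{s-1}{m-1}+\beta\binom{s-1}{m-2}=0\qquad\text{for }m\in\{r-1,r\},
\]
we get $dF=\alpha a\,dz-\beta a^2\,dy$ on this piece. This settles the case $\omega\notin\mathbb Z$.

By homogeneity, $F(y,z)=y^{(r+1)/(r-1)}f(z/y^{r/(r-1)})$ for a continuous function $f$. At a point that corresponds to an integer $\omega$, our formula shows that $f$ has both one-sided derivatives. The right one is larger, because $\alpha$ increases with $s$. So $f$ lies above its right tangent up to an error of smaller order, as required.
\end{proof}

Next we compare the two scale-free quantities
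\[
\varphi(\omega)=\lin{\omega}{r-1}^{r-2}\Big/\lin{\omega}{r-2}^{r-1}\qquad\text{and}\qquad
\chi(\omega)=\lin{\omega}{r-2}\lin{\omega}{r}\Big/\lin{\omega}{r-1}^2 .
\]
We know that $\varphi$ is strictly increasing for $\omega>r-2$. Define $\Gamma$ on $[0,1]$ by
\[
\Gamma(1-w^2)=\frac{1+(r-1)w}{(1+w)^{r-1}}\qquad(0\le w\le1).
\]
The following estimate plays the part of the extension lemma in~\cite{MWZ}.

\begin{claim}\label{c:Gamma}
The function $\chi$ is strictly increasing on $[r-1,\infty)$. If $s\ge r$ is an integer and $r-1\le\omega\le s$, then
\[
\varphi(\omega)/\varphi(s)\le\Gamma\bigl(\chi(\omega)/\chi(s)\bigr).
\]
\end{claim}

\begin{proof}
First let $\omega\in[s-1,s]$ and put $w=\tau/(1-(r-1)\tau)\in[0,1]$. From~\eqref{eq:piece} we get $\chi(\omega)=(1-w^2)\chi(s)$ and $\varphi(\omega)=\Gamma(1-w^2)\varphi(s)$. So $\chi$ is strictly increasing, and on this interval the estimate holds with equality.

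For $z=1-w^2$ one computes
\[
\frac{d\log\Gamma(z)}{d\log z}=\frac{(r-1)(r-2)(1-w)}{2(1+(r-1)w)},
\]
which increases with $z$. Thus $\log\Gamma$ is a convex function of $\log z$ that vanishes at $z=1$. Consequently $\Gamma(z)\Gamma(z')\le\Gamma(zz')$ for all $z,z'\in[0,1]$. The general case follows by cutting $[\omega,s]$ at the integers and multiplying the equalities for the pieces.
\end{proof}

\section{Three cliques}\label{sec:three}

By Claim~\ref{c:chain} the next result implies Theorem~\ref{thm:three}, even for weighted graphs.

\begin{thm}\label{thm:S}
The statement $(S_r)$ holds for every $r\ge2$.
\end{thm}

We first outline the argument. As in~\cite{Raz,Nik,Rei}, we take a worst counterexample and differentiate. As in~\cite{MWZ}, we then apply the induction hypothesis to the links, sum a linear inequality over the vertices, and arrive at an impossible bound on a clique count of lower order. The new difficulty is that nothing is prescribed below $k_{r-1}$. The counterexamples do not form a compact set, and in the links we have no upper bound on $k_1,\dots,k_{r-3}$. We therefore bound the total weight artificially and show that this bound is not attained. The linear inequality will involve only $k_{r-2}(\GG_v)$, $k_{r-1}(\GG_v)$, and a constant, and its sum will make the total weight too small.

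\begin{proof}[Proof of Theorem~\ref{thm:S}]
Let $r\ge3$ be minimal such that $(S_r)$ fails. Take a counterexample, rescaled so that $N_{r-1}=1$, and a number $L>(2r)^{r-2}$ exceeding its total weight. The weighted graphs on the same vertex set with $N_{r-1}\le1$ and $k_1\le L$ form a compact set. Let $\GG$ maximise $D$ on this set and, subject to this, minimise $k_1$.

We discard the vertices of weight zero. Since $D(\GG)>0$, the pair $(a,\omega)$ that matches $\GG$ at $r-1$ and $r$ exists and has $\omega>r$. We rescale $\GG$, together with the compact set, so that $a=1$. Put $s=\lfloor\omega\rfloor$, define $u$, $\alpha$, $\beta$ by~\eqref{eq:ab}, and write
\[
X_v=k_{r-2}(\GG_v),\qquad Y_v=k_{r-1}(\GG_v),\qquad Z_v=k_r(\GG_v).
\]
We have $X_v>0$ for every $v$, as otherwise we could set $x_v=0$ without changing $D$.

\step{First Step: Bounding the total weight.}
We are allowed to decrease $x_v$. So Claim~\ref{c:tangent} gives $Z_v-\alpha Y_v+\beta X_v\le0$, whence $Y_v/X_v\ge\beta/\alpha$. Moreover $N_{r-1}(\GG)\le\omega\le r(u+1)$, by Fact~\ref{f:KK} applied to the multipartite graph with parameters $(1,\omega)$. Using Fact~\ref{f:KK} in the link we obtain
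\[
N_{r-2}(\GG_v)\ge\frac{(r-1)Y_v}{X_v}\ge\frac{u+1}2\ge\frac{N_{r-1}(\GG)}{2r}.
\]
As $N_{r-1}(\GG)^{r-1}=\sum_vx_vN_{r-2}(\GG_v)^{r-2}$, this shows $k_1(\GG)\le(2r)^{r-2}N_{r-1}(\GG)$. So the constraint on $k_1$ holds strictly.

\step{Second Step: Varying the weights.}
Every weighted graph close to $\GG$ lies in our compact set once it is rescaled to have the same $k_{r-1}$ as $\GG$. Hence $\GG$ is a local maximum of $D/k_{r-1}^{(r+1)/(r-1)}$. By Claim~\ref{c:tangent}, no variation of the weights decreases $k_{r+1}-\alpha k_r+M\beta k_{r-1}$ to first order, where
\[
M=1+\frac{(r+1)D(\GG)}{(r-1)\beta\,k_{r-1}(\GG)}>1.
\]
We vary $x_v$ in both directions, and we multiply the weights of all edges at $v$ by a factor slightly smaller than $1$. This yields
\[
Z_v-\alpha Y_v+M\beta X_v=0\qquad\text{and}\qquad rZ_v-(r-1)\alpha Y_v+(r-2)M\beta X_v\le0 .
\]
Together with $Z_v\ge0$ these relations imply $M\beta X_v\le\alpha Y_v\le2M\beta X_v$.

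\step{Third Step: A linear inequality for the links.}
Put
\[
\xi_v=\frac{X_v}{\binom s{r-2}M^{r-2}}\qquad\text{and}\qquad\eta_v=\frac{Y_v}{\binom s{r-1}M^{r-1}}.
\]
Fix $v$. Since $2\beta/\alpha=\binom s{r-1}/\binom s{r-2}$, we have $\xi_v/\eta_v=2M\beta X_v/(\alpha Y_v)=1+w$ for some $w\in[0,1]$. Since $\alpha^2/(4\beta)=\chi(s)$, the equation for $Z_v$ gives
\[
X_vZ_v/Y_v^2=(1-w^2)\chi(s)/M\le(1-w^2)\chi(s).
\]
Choose $\omega^*\in[r-1,s]$ with $\chi(\omega^*)=(1-w^2)\chi(s)$, and let $\omega'=\omega_{r-1}(\GG_v)$. By $(S_{r-1})$ we have $\chi(\omega')\le X_vZ_v/Y_v^2$, so that $\omega'\le\omega^*$. Now Claim~\ref{c:Gamma} shows
\[
\frac{\eta_v^{r-2}}{\xi_v^{r-1}}=\frac{\varphi(\omega')}{\varphi(s)}\le\Gamma(1-w^2)=\bigl(1+(r-1)w\bigr)\frac{\eta_v^{r-1}}{\xi_v^{r-1}},
\]
that is,
\begin{equation}\label{eq:linear}
1\le(r-1)\xi_v-(r-2)\eta_v.
\end{equation}

\step{Fourth Step: Summation.}
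Let $\varepsilon=s+1-\omega$. By~\eqref{eq:link},
\[
\sum_vx_v\xi_v=\frac{\omega-(r-2)\varepsilon}{M^{r-2}}\qquad\text{and}\qquad\sum_vx_v\eta_v=\frac{\omega-(r-1)\varepsilon}{M^{r-1}}.
\]
So~\eqref{eq:linear} leads to
\[
k_1(\GG)\le(r-1)\frac{\omega-(r-2)\varepsilon}{M^{r-2}}-(r-2)\frac{\omega-(r-1)\varepsilon}{M^{r-1}}.
\]
As a function of $M\ge1$ the right side is strictly decreasing, and at $M=1$ it equals $\omega$. Thus $k_1(\GG)<\omega$. In the notation of Claim~\ref{c:chain} we have $\varrho_1<1=\varrho_{r-1}=\varrho_r$, contrary to that claim.
\end{proof}

\begin{cor}\label{cor:region}
Let $1\le p<q<r$.
\begin{enumerate}
\item[(a)] The triples $(k_p(\GG),k_q(\GG),k_r(\GG))$ of the weighted graphs with $k_q(\GG)>0$ are precisely the triples
\[
\left(\lin{\omega}{p}a^p+z,\ \lin{\omega}{q}a^q,\ \lin{\omega}{r}a^r\right)\qquad\text{with }a>0,\ \omega\ge r-1,\ z\ge0.
\]
\item[(b)] If $(a,\omega)$ matches $\GG$ at $p$ and $q$, then the minimum of $k_r$ over all weighted graphs with the same values of $k_1$, $k_p$, and $k_q$ as $\GG$ is $\lin{\omega}{r}a^r$.
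\end{enumerate}
\end{cor}

\begin{proof}
(a) Given $\GG$, choose $a$ and $\omega\ge r-1$ so that the last two coordinates are correct. If $\omega>r-1$, then $z\ge0$ by the strict part of Claim~\ref{c:chain}. If $\omega=r-1$ and $z<0$, then the pair matching $\GG$ at $p$ and $q$ has its second entry above $r-1$, which contradicts $k_r(\GG)=0$. Conversely, each such triple is realised by the disjoint union of the multipartite graph with parameters $(a,\omega)$ and a suitably weighted $K_p$.

(b) We have $k_1(\GG)\ge a\omega$, trivially if $p=1$ and by Claim~\ref{c:chain} for $1<p<q$ otherwise. So the lower bound is attained by adding isolated vertices to the multipartite graph.
\end{proof}

\section{Multipartite graphs}\label{sec:multi}

From now on all graphs are unweighted. We use $k_0=1$, $k_\ell=0$ for $\ell<0$, $z^+=\max(z,0)$, and
\[
k_\ell(G\vee a)=k_\ell(G)+a\,k_{\ell-1}(G).
\]
Sets of vertices are identified with the subgraphs they induce. We abbreviate $h_\ell(|U|,e(U))$ to $h_\ell(U)$, and for $|U|\le1$ we put $h_\ell(U)=k_\ell(U)$. We shall use Zykov's theorem~\cite{Zyk} that $T_j(n)$ maximises every $k_\ell$ among the $K_{j+1}$-free graphs with at most $n$ vertices.

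Let $M_j(n)$ be $T_j(n)$ without a smallest class, which is empty if $n<j$. Then $T_j(n+1)$ arises from $T_j(n)$ by adding a vertex with neighbourhood $M_j(n)$. The graph $M_j(n+1)$ equals $M_j(n)$ if $j$ divides $n+1$, and otherwise it has one more vertex.

The frames of order $n$ in which $A$ has $j-1$ classes are given by $1\le b\le n/(j+1)$ and $A=M_j(n-b)$. At the ends of the interval of such a frame, $h_\ell$ counts the $\ell$-cliques of
\[
A\vee(a+1)\vee(b-1)=T_j(n-b+1)\vee(b-1)\qquad\text{and}\qquad A\vee a\vee b=T_j(n-b)\vee b.
\]
So these intervals tile $[t_j(n),t_{j+1}(n)]$, and $h_\ell(n,\cdot)$ is well defined. It is concave on this range, with slopes $k_{\ell-2}(M_j(n-b))$. For $\ell\ge2$ it vanishes up to $t_{\ell-1}(n)$ and increases strictly afterwards. Furthermore,
\begin{equation}\label{eq:slope}
\text{on $[0,t_j(n)]$ all slopes of $h_\ell(n,\cdot)$ are at most $k_{\ell-2}(M_j(n))$.}
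\end{equation}
Indeed, in the frames concerned $A$ has at most $j-2$ classes, each of size at most $a+b$. So $a+b\ge n/j$ and $|A|\le|M_j(n)|$, and Zykov's theorem applies.

Call a graph \emph{listed} if it is of type (I), (II), or (III) for a frame whose interval contains its number of edges.

\begin{fact}\label{f:listed}
A listed graph has $h_r(n,e)$ cliques of size $r$. If $m\le a-b$ in~\eqref{eq:m}, then one of its edges lies in exactly $k_{r-2}(A)$ of them. If $e=t_j(n)$, then it is $T_j(n)$.
\end{fact}

\begin{proof}
Each edge of $J$ in (I), each deleted edge in (II), and each inserted edge in (III) accounts for $k_{r-2}(A)$ cliques, and no $r$-clique contains two such edges. This proves the first assertion. For the second one take an edge of $J$, or a remaining edge between a vertex of the last class and the class chosen for it, or an inserted edge.

If $t_j(n)$ is the left end of the interval, then $b=1$ and $m=a$, and the last assertion is clear. If it is the right end, then $m=0$ and $A\vee a\vee b=T_j(n)$. In this case (II) is trivial and (I) follows from the uniqueness part of Mantel's theorem. In (III) either $a=1$, which is trivial, or $a=2$ and there is only one class of size $3$, which leads back to (I).
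\end{proof}

Now let $A$ be a nonempty complete multipartite graph whose classes have size $a$ or $a+1$, where $a\ge1$. Write $A=B\vee a_0$, where $a_0$ is the size of a smallest class. We compare a graph $U$ with the join of $A$ and an independent set by means of
\[
L^A_\ell(U)=k_\ell(A)+(|U|-|A|)\,k_{\ell-1}(A)\qquad\text{and}\qquad\df_A(U)=L^A_2(U)-e(U).
\]
We call $\df_A(U)$ the \emph{deficit} of $U$. We say that $U$ is \emph{$A$-tame} if
\[
|U|\le|A|+a\qquad\text{and}\qquad\df_A(U)\le|A|+a+1-|U|.
\]

\begin{claim}\label{c:lin}
If $U$ is $A$-tame and $\ell\ge 2$, then $h_\ell(U)\ge L^A_\ell(U)-\df_A(U)^+k_{\ell-2}(B)$. The inequality is strict if $|U|\ge|A|$, $\df_A(U)<0$, and $A$ has at least $\ell-1$ classes.
\end{claim}

\begin{proof}
Put $d=|U|$. For $d>|A|$ use the frame $(B,a_0,d-|A|)$ and the monotonicity of $h_\ell$. Strict monotonicity gives the second assertion.

Let $d\le|A|$, and let $A$ have $i$ classes. The graphs $M_p=M_i(p)$ with $d\le p<|A|$ form an increasing sequence of subgraphs of $B$, and
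\[
t_i(d)-e(U)=\df_A(U)+\sum_p(|A|-|M_p|).
\]
So~\eqref{eq:slope} yields
\[
h_\ell(U)\ge k_\ell(A)-\sum_p\Bigl(k_{\ell-1}(M_p)+(|A|-|M_p|)k_{\ell-2}(M_p)\Bigr)-\df_A(U)^+k_{\ell-2}(B).
\]
Each summand counts the $(\ell-1)$-cliques of an $i$-partite graph of order $|A|$, and is therefore at most $k_{\ell-1}(A)$.
\end{proof}

Suppose that we delete a nonempty set $S$ of vertices from a graph $G$ with $n$ vertices and $e$ edges, in the order $u_1,u_2,\dots$. Put $W=V(G)\setminus S$ and $W_i=N(u_i)\setminus\{u_1,\dots,u_{i-1}\}$. Then
\begin{equation}\label{eq:delete}
k_r(G)=k_r(W)+\sum_ik_{r-1}(W_i)\qquad\text{and}\qquad e=e(W)+\sum_i|W_i|.
\end{equation}

\begin{cor}\label{cor:delete}
Suppose that $k_\ell\ge h_\ell$ holds for all $\ell$ and all graphs of order less than $n$. If $r\ge 3$, $\df_A(W)\ge0$, and $W,W_1,W_2,\dots$ are $A$-tame, then
\[
k_r(G)\ge L^A_r(G)-\df_A(G)\,k_{r-2}(A)+k_{r-3}(B)\Bigl(a_0\df_A(W)-\sum_i\df_A(W_i)^+\Bigr).
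\]
If equality holds, then $k_r(W)$ and all $k_{r-1}(W_i)$ are equal to the lower bounds from Claim~\ref{c:lin}.
\end{cor}

\begin{proof}
Insert these bounds into~\eqref{eq:delete}. Then use $\sum_i(|W_i|-|A|)=\df_A(W)-\df_A(G)$ and $k_{r-2}(A)-k_{r-2}(B)=a_0k_{r-3}(B)$.
\end{proof}

Observe that if $n=|A|+x+x'$ and $e=e(A\vee x\vee x')-\mu$, then
\begin{equation}\label{eq:main-term}
L^A_r(G)-\df_A(G)\,k_{r-2}(A)=k_r(A\vee x\vee x')-\mu\,k_{r-2}(A).
\end{equation}
Sets with a larger deficit will be handled by the next claim.

\begin{claim}\label{c:T}
Let $3\le r\le j+1$, and let $T=Q\vee a$ be a Tur\'an graph with $j$ classes, the smallest of which has size $a\ge1$. Suppose that $k_r\ge h_r$ holds for all graphs with $|T|$ vertices and at most $e(T)$ edges. Let $y\ge1$, and let $N$ be a graph of order $|T|-y$ with $k_\ell(N)=h_\ell(N)$ for all $\ell$. If
\[
\Lambda=\frac{k_{r-1}(T)-k_{r-1}(N)}y\ge k_{r-2}(Q),
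\]
then $k_r(N\vee y)-\Lambda e(N\vee y)\ge k_r(T)-\Lambda e(T)$.
\end{claim}

\begin{proof}
If $e(N)\le t_{j-1}(|N|)$, then $e(N\vee y)\le e(T)$ and we are done by~\eqref{eq:slope}. So let $e(N)>t_{j-1}(|N|)$. If $y\ge a$, then
\[
k_{r-1}(N)>k_{r-1}(T_{j-1}(|N|))\ge k_{r-1}(Q)-(y-a)k_{r-2}(Q)=k_{r-1}(T)-y\,k_{r-2}(Q),
\]
contrary to the hypothesis. Thus $y<a$. Put $N_0=Q\vee(a-y)$ and $d_\ell=k_\ell(N_0)-k_\ell(N)$. Then $\Lambda=k_{r-2}(Q)+d_{r-1}/y$, so $d_{r-1}\ge0$ and $e(N)\le e(N_0)$.

Going down from $e(N_0)$ to $e(N)$ we pass through frames $(B_i,a_i,a-y-i)$ with $B_i\vee a_i=T_{j-1}(|Q|+i)$, say for $i=0,\dots,t$. Their intervals are longer than $y$, whence $d_{r-1}\ge y\sum_{i<t}k_{r-3}(B_i)$. The graph $B_{i+1}\vee a$ arises from $B_i\vee a$ by adding at most one vertex. As all classes have size at least $a$, the neighbourhood of that vertex embeds into $B_i$. Since $B_0\vee a\subseteq Q$, we obtain
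\[
k_{r-2}(B_t\vee a)\le k_{r-2}(Q)+\sum_{i<t}k_{r-3}(B_i)\le\Lambda.
\]
On the $i$-th interval $h_r+a\,h_{r-1}$ has the slope $k_{r-2}(B_i\vee a)\le\Lambda$. Hence $d_r+a\,d_{r-1}\le\Lambda d_2$, and
\begin{align*}
k_r(N\vee y)-k_r(T)&=y(a-y)k_{r-2}(Q)-d_r-y\,d_{r-1}=y(a-y)\Lambda-d_r-a\,d_{r-1}\\
&\ge\Lambda\bigl(y(a-y)-d_2\bigr)=\Lambda\bigl(e(N\vee y)-e(T)\bigr).\qedhere
\end{align*}
\end{proof}

\section{Good sets}\label{sec:good}

In this section we look for a set $S$ for which the last bracket in Corollary~\ref{cor:delete} is large. Only vertices and edges are counted here, so $r$ plays no part.

Fix a graph $A$ and integers $a\ge1$, $0\le c\le a$, and $\mu\le a-c$, and put $s=a+c+1$. Let $G$ be a graph with a vertex set $V$ of size $|A|+s$ and with $e(A\vee(a+1)\vee c)-\mu$ edges. For $S\subseteq V$ and $u\in V$ we write
\begin{gather*}
y(S)=|S|-c,\qquad\delta(S)=\df_A(V\setminus S),\\
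X_u=V\setminus N(u),\qquad y_u=y(X_u),\qquad\delta_u=\delta(X_u)^+.
\end{gather*}
Note that $u\in X_u$. Counting edges gives, for disjoint sets $S$ and $I$,
\begin{align}
\delta(S\cup I)&=\delta(S)-\sum_{v\in I}\bigl(|S\cup X_v|-s\bigr)-e(I),\label{eq:add}\\
\sum_{u\in S}y_u&=(a+1)y(S)+\mu-\delta(S)-e(S).\label{eq:sumy}
\end{align}
Call $S$ \emph{closed} if $|S\cup X_v|\ge s$ for all $v\notin S$. In this case $\delta(S')\le\delta(S)$ for all $S'\supseteq S$. The \emph{cost} of an ordering $u_1,u_2,\dots$ of $S$ is
\[
\sum_i\delta\bigl(X_{u_i}\cup\{u_1,\dots,u_{i-1}\}\bigr)^+,
\]
which is the sum $\sum_i\df_A(W_i)^+$ from Corollary~\ref{cor:delete}. We say that $S$ is \emph{good} if $|S|>c$, $\delta(S)\ge0$, and some ordering of $S$ costs less than $a\,\delta(S)+\mu^+$.

\begin{prop}\label{p:good}
Suppose that every set $X_u$ is closed and has $y_u\ge1$, and that
\[
\kappa=\max_{|S|>c}\frac{\delta(S)}{y(S)}\qquad\text{satisfies}\qquad\frac{\mu^+}{a+1-c}<\kappa<1.
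\]
If there is no good set, then $\mu\le0$ and there is a closed set $S$ such that $|S|=a$, $0<\delta(S)<a-c$, and
\[
\delta(X_u)=\delta(X_u\cup S)=\delta(S)\qquad\text{for all }u\in S.
\]
The number of nonadjacent pairs between this set and $V\setminus S$ is $a-c+\mu-\delta(S)+e(S)$.
\end{prop}

\begin{proof}
Let $S$ attain the maximum $\kappa$. Write $x=|S|$, $y=y(S)$, $\delta=\delta(S)=\kappa y$, and $Z=y-\delta+\mu$. Since $0<\delta<y$, we have $y\ge2$. Comparing $S$ with the sets that have one vertex more or less, we see from~\eqref{eq:add} and $0<\kappa<1$ that $S$ is closed and that
\begin{equation}\label{eq:inner}
|S\cup X_u|\le s-1\qquad\text{for all }u\in S.
\end{equation}
For $u\in S$ put $I_u=S\setminus X_u$ and $O_u=X_u\setminus S$, and let $i_u$ and $o_u$ be the sizes of these sets. Then $y_u=y+o_u-i_u$, so~\eqref{eq:sumy} gives
\begin{equation}\label{eq:Omega}
\sum_{u\in S}y_u=ay+Z-e(S)\qquad\text{and}\qquad\Omega:=\sum_{u\in S}o_u=(a-x)y+Z+e(S).
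\end{equation}
Adding the vertices of $I_u$ to $X_u$ one at a time and using~\eqref{eq:inner} we get
\begin{equation}\label{eq:fill}
\delta(X_u)-\delta(X_u\cup S)\le\sum_{v\in I_u}(o_v-1).
\end{equation}
In any ordering of any set, a vertex $u$ contributes at most $\delta_u\le\kappa y_u$ to the cost. As $S$ is not good, the nonnegative numbers $\varepsilon_u=\kappa y_u-\delta_u$ satisfy
\begin{equation}\label{eq:eps}
\sum_{u\in S}\varepsilon_u\le\kappa\bigl(Z-e(S)\bigr)-\mu^+.
\end{equation}

\step{First Step: We have $a-1\le x\le a+1$.}
If $x\ge a+2$, then $\delta>\mu^+$, and $\Omega\ge0$ yields $Z-e(S)\le2(Z-y)=2(\mu-\delta)<0$. This contradicts~\eqref{eq:eps}.

Now let $x\le a-2$, and order $S$ uniformly at random. Consider $u\in S$, and let $I$ be the set of its neighbours that precede it. Each vertex of $I_u$ lies in $I$ with probability $\frac12$, and each edge of $I_u$ with probability $\frac13$. As $X_u$ is closed, \eqref{eq:add} shows that
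\[
\delta(X_u\cup I)=(1-\tau)\delta(X_u)+\tau\delta(X_u\cup S)
\]
for a random $\tau\in[0,1]$ of mean at least $\frac13$. So the contribution of $u$ is at most $\min\bigl(\delta_u,(1-\tau)\delta_u+\tau\delta\bigr)$, and its mean is at most $\frac23\delta_u+\frac13\delta$. Since $\kappa Z=(1-\kappa)\delta+\kappa\mu<\delta+\mu^+$, the expected cost is at most
\[
\tfrac23(a\delta+\kappa Z)+\tfrac13(a-2)\delta<a\delta+\mu^+.
\]
Thus $S$ is good, a contradiction.

\step{Second Step: We have $\delta_u\le\delta$ for all $u\in S$.}
Suppose that $\xi=\delta_u-\delta\ge1$. We show that $X_u$ is good. As $S$ is closed, $i_u\ge1$. Furthermore $\kappa(o_u-i_u)=\xi+\varepsilon_u$, whence $o_u\ge3$. So~\eqref{eq:inner} gives $y\le a-3$, and consequently $c\ge2$ and $\mu\le a-2$.

Every $w\notin S$ satisfies
\begin{equation}\label{eq:yw}
y_w=\bigl(|S\cup X_w|-s\bigr)+(a+1-x)+|X_w\cap S|.
\end{equation}
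By~\eqref{eq:add} and~\eqref{eq:fill} it follows that
\[
\sum_{w\in O_u}y_w\le\delta-\delta(X_u\cup S)+2o_u+\Omega\le\sum_{v\in I_u}o_v-i_u+2o_u+\Omega.
\]
On the other hand, $\sum_{v\in I_u}y_v\ge i_uy+\sum_{v\in I_u}o_v-\bigl(2e(S)-i_u\bigr)$. As $X_u=(S\setminus I_u)\cup O_u$ and $i_u\ge a-x$, we infer from~\eqref{eq:Omega} that
\[
\sum_{w\in X_u}y_w\le ay+2Z+2e(S)+2(o_u-i_u).
\]
Multiplying by $\kappa$ and bounding $\varepsilon_u$ by~\eqref{eq:eps} we obtain
\[
\sum_{w\in X_u}\delta_w\le a\delta+2\xi+4\kappa Z-2\mu^+\le a\delta+2\xi+\mu^++\bigl[4\kappa(1-\kappa)y+(4\kappa-3)\mu^+\bigr].
\]
The square bracket is at most $y$ if $\kappa\le\frac34$, and at most $\bigl(1-4(1-\kappa)^2\bigr)(a-2)$ otherwise. In both cases it is less than $a-2\le(a-2)\xi$. So the sum is less than $a\delta_u+\mu^+$, and $X_u$ is good.

\step{Third Step: We have $x\ne a+1$.}
Suppose that $x=a+1$. Then $D=\delta-\mu^+$ is positive. The integers $\gamma_u=\delta-\delta_u$ for $u\in S$ are nonnegative, and as $S$ is not good their sum is at most $D$. With $j_u=i_u-o_u$ we have $\gamma_u\ge\kappa j_u$, and by~\eqref{eq:Omega}
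\[
\sum_{u\in S}j_u=2e(S)-\Omega=\Omega+2(\delta-\mu)\ge\Omega+2D.
\]
Therefore $\kappa(\Omega+2D)\le D$, and there is some $v\in S$ with
\begin{equation}\label{eq:v}
j_v\ge1,\qquad\gamma_v\ge1,\qquad\gamma_v(\Omega+2D)\le j_vD.
\end{equation}
We show that $X_v$ is good. If $u,u'\in S$ are adjacent, then $s\le|X_u\cup X_{u'}|\le s-1+o_u$ by~\eqref{eq:inner}. So $i_u\ge1$ implies $o_u\ge1$. In particular $j_v\le i_v\le\Omega$, whence $\gamma_v<D$ and $\delta(X_v)=\delta_v>0$. For $w\in O_v$ we deduce from~\eqref{eq:yw}, \eqref{eq:add}, and~\eqref{eq:fill} that
\[
y_w\le\Bigl(\gamma_v+\sum_{u\in I_v}(o_u-1)\Bigr)+\Bigl(i_v+\sum_{u\in S\setminus I_v}o_u\Bigr)=\gamma_v+\Omega,
\]
and so $\delta_w\le\kappa(\Omega+D)\le\delta$. Thus no vertex of $X_v$ contributes more than $\delta=\delta_v+\gamma_v$.

Order $X_v$ so that $O_v$ comes first. A vertex $u\in S$ with $o_u=0$ has $X_u=S$, so $X_u\cup O_v\supseteq X_v$ and $u$ contributes at most $\delta_v$. The same bound holds for $v$. There are at most $\Omega-i_v\le\Omega-j_v$ other vertices in $X_v$. Hence the cost is at most
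\[
(a+1-j_v)\delta_v+(\Omega-j_v)\gamma_v=a\delta_v-(j_v-1)\delta+(\Omega-1)\gamma_v.
\]
By~\eqref{eq:v} we have $\Omega\gamma_v\le(j_v-2)\delta$. So the cost is less than $a\delta_v$, and $X_v$ is good.

\medskip
We are left with $x\le a$. Every ordering of $S$ costs at least $a\delta+\mu^+$, while each vertex contributes at most $\delta$. So $x=a$, $\mu\le0$, and every contribution in every ordering equals $\delta$. Putting $u$ first or last gives the two equations, and~\eqref{eq:Omega} gives the final assertion.
\end{proof}

\section{Extremal graphs}\label{sec:ext}

We now prove Theorem~\ref{thm:ext}. The plan is as follows. If some edge lies in as many $r$-cliques as the slope of $h_r$ allows, we remove it and use induction. Otherwise we remove a whole set of vertices, in the spirit of Erd\H os's proof~\cite{Erd} of Tur\'an's theorem. The set is chosen to maximise a ratio, and this choice bounds the numbers of cliques in all neighbourhoods from below. Very sparse sets are excluded by Claim~\ref{c:T}. After that we apply Proposition~\ref{p:good} twice, once from each end of the interval containing $e$. The cases of equality on the way produce the listed graphs.

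\begin{proof}[Proof of Theorem~\ref{thm:ext}]
By Fact~\ref{f:listed} it suffices to prove the following: if $r\ge3$ and $G$ has $n$ vertices, $e>t_{r-1}(n)$ edges, and
\begin{equation}\label{eq:few}
k_r(G)\le h_r(n,e),
\end{equation}
then $G$ is listed. We argue by induction on $n$, and for fixed $n$ on $e$, for all $r$ at once. In particular, $k_\ell\ge h_\ell$ holds for all $\ell$ and all earlier graphs.

Let $(A,a,b)$ be the frame for which~\eqref{eq:m} holds with $0\le m\le a-b$, and let $A$ have $j-1$ classes. Then $j\ge r-1$, and $\lambda=k_{r-2}(A)$ is positive. If $B$ arises from $A$ by deleting one class, then $k_\ell(B)>0$ for $0\le\ell\le r-3$. The \emph{weight} of a pair of vertices is the number of $(r-2)$-cliques in their common neighbourhood.

\step{First Step: Edges of weight $\lambda$.}
Since $h_r(n,e-1)=h_r(n,e)-\lambda$, all edges have weight at most $\lambda$. Suppose that an edge $uv$ has weight $\lambda$. Then $G'=G-uv$ is listed, by induction or, if $e-1=t_{r-1}(n)$, by Tur\'an's theorem.

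We may take $(A,a,b)$ as the frame of $G'$. To see this, suppose that $m=a-b$ and that $G'$ is listed for the preceding frame $(A^\circ,a^\circ,b^\circ)$. If $b=1$, then $G'=T_j(n)$ by Fact~\ref{f:listed}. If $b\ge2$, then $A^\circ\supseteq A$ and $G'$ has an edge of weight $k_{r-2}(A^\circ)$, so $A^\circ=A$ and $a^\circ=a+1$. Then $A$ has no class of size $a^\circ+1$, and no edges are deleted in (II). In all these cases $G'$ is of type (I) for $(A,a,b)$.

Let $G'=A\vee J$ be of type (I). If $u,v\in J$, then they have no common neighbour in $J$, and $G$ is of type (I). Otherwise they lie in a class of $A$, say of size $a'$, where $A=B\vee a'$. Their weight is
\[
\lambda+(a+b-a')k_{r-3}(B)+e(J)k_{r-4}(B).
\]
So $a'=a+1$, $b=1$, and either $r=3$ or $e(J)=0$. Accordingly $G$ is of type (III) or (I).

If $G'$ is of type (III), then $u$ and $v$ have $\lambda=n-a-1$ common neighbours. So they lie in a class of size $a+1$ and have no common neighbour there. Thus $G$ is of type (III).

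Let $G'$ be of type (II), with last class $C$. If $uv$ is a deleted edge, then $G$ is of type (II). If $u,v\in C$, then $b\ge2$, and their common neighbourhood arises from $A\vee a$ by removing at most $m+1<a$ vertices from at most two classes of size $a$. It contains a copy of $A$ with one class enlarged, so the weight exceeds $\lambda$. If $u$ and $v$ lie in a class of $A\vee a$ of size $a$, then every common neighbour in $C$ would raise their weight above $\lambda$. So all deleted edges go to that class. If they lie in a class of size $a+1$ and $A=B\vee(a+1)$, then their weight is at least
\[
k_{r-2}(B\vee a)+b\,k_{r-3}(B)=\lambda+(b-1)k_{r-3}(B),
\]
so $b=1$. In the last two cases $G'$ is of type (I), which has been dealt with.

From now on we may assume that
\begin{equation}\label{eq:light}
\text{every edge of $G$ has weight less than $\lambda$.}
\end{equation}

\step{Second Step: Two consequences of the induction hypothesis.}
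The first one is:

\smallskip
$(*)$ \emph{Let $|W|<n$ and $t_{j-1}(|W|)<e(W)\le t_j(|W|)$. Suppose that $k_r(W)=h_r(W)$ and, if $j=r-1$, also $k_{r-1}(W)=h_{r-1}(W)$. Then $W$ is listed.}
\smallskip

For $j\ge r$ this is the induction hypothesis. For $j=r-1$ the graph $W$ is $K_r$-free. If $r=3$, this makes it of type (I). If $r\ge4$, it is listed with respect to $r-1$. Should it be of type (III), then $r=4$, so only one class contains edges and $W$ is of type (I).

The second consequence is:

\smallskip
$(**)$ \emph{If $G=W\vee a$, and $m=0$ or $A$ has a class of size $a$, then $G$ is listed.}
\smallskip

Here $e(W)=e(A\vee b)-m$ and $h_r(n,e)=h_r(W)+a\,h_{r-1}(W)$. By~\eqref{eq:few} and $(*)$, the graph $W$ is listed, say for the frame $(B,a^\circ,b^\circ)$. If $m=0$ and $A\vee b$ is a Tur\'an graph, then $W=A\vee b$ and we are done. Otherwise $a^\circ\in\{a-1,a,a+1\}$. For $a^\circ\le a$ the graph $G$ is listed for $(B\vee a,a^\circ,b^\circ)$. For $a^\circ=a+1$ we have $m=0$ and $b^\circ=b<a$, and all classes of $A$ have size $a+1$. Then $W$ is of type (I), and $G$ is of type (I) for $(B\vee a,a,b+1)$.

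\step{Third Step: Sparse sets.}
For $0\le c\le b$ put $T^c=T_j(n-c)$ and $\lambda_c=k_{r-2}(M_j(n-c))$. Then $\lambda_0\ge\dots\ge\lambda_b=\lambda$. For $c<b$ we have $\lambda_c=\lambda$ only if $c=b-1$ and all classes of $A$ have size $a+1$. Call $U\subseteq V(G)$ \emph{$c$-sparse} if $|U|<n-c$ and
\[
\Lambda_c(U):=\frac{k_{r-1}(T^c)-h_{r-1}(U)}{n-c-|U|}\ge\lambda_c.
\]

If a vertex $v$ has degree $d>n-b$, then $N(v)$ is $(n-d-1)$-sparse. Indeed, every neighbourhood in $T_j(d)$ contains a copy of $A$, so~\eqref{eq:light} gives
\[
(r-1)k_{r-1}(N(v))<\lambda d\le(r-1)k_{r-1}(T_j(d)).
\]
Hence $e(N(v))\le t_j(d)-1$. Deleting a vertex from a smallest class of $T_j(d+1)$ leaves at least $t_j(d)-1$ edges, and therefore at least $h_{r-1}(N(v))$ cliques of size $r-1$. This is the assertion.

Suppose that there is a $c$-sparse set for some $c<b$, and let $c$ be minimal. Put $T=T^c$. By the previous paragraph all degrees are less than $|T|$. Choose $W$ with $|W|<|T|$ for which $\Lambda=\Lambda_c(W)$ is maximal. Put $y=|T|-|W|$, and let $N$ be a graph with $k_\ell(N)=h_\ell(W)$ for all $\ell$. We apply~\eqref{eq:delete} to the $y+c$ vertices outside $W$. The maximality of $\Lambda$ and Claim~\ref{c:T} yield
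\begin{align*}
k_r(G)-\Lambda e&\ge k_r(N)-\Lambda e(N)+(y+c)\bigl(k_{r-1}(T)-\Lambda|T|\bigr)\\
&=k_r(N\vee y)-\Lambda e(N\vee y)+c\bigl(k_{r-1}(T)-\Lambda|T|\bigr)\\
&\ge k_r(T\vee c)-\Lambda e(T\vee c).
\end{align*}
Between $e(T\vee c)$ and $e$ the slopes of $h_r(n,\cdot)$ are $\lambda_{c+1},\dots,\lambda_b$. So~\eqref{eq:few} forces $\Lambda=\lambda_c=\lambda$.

Whether or not a sparse set exists, it follows that all degrees are at most $n-b=|A|+a$. Moreover, every set $U$ with $|U|\le|A|+a$ satisfies
\begin{equation}\label{eq:tame}
\begin{cases}
\df_A(U)\le0&\text{if all classes of $A$ have size $a+1$,}\\
\df_A(U)<|A|+a+1-|U|&\text{otherwise.}
\end{cases}
\end{equation}
To check this, put $y=|A|+a+1-|U|$ and assume first that $y\le a$. In the first case $\Lambda_{b-1}(U)\le\lambda$, so $h_{r-1}(U)\ge k_{r-1}(A\vee(a+1-y))>0$ and $e(U)\ge e(A\vee(a+1-y))$. In the second case $U$ is not $(b-1)$-sparse. With $A=B\vee a$ this gives
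\[
e(U)>e\bigl(B\vee(a+1)\vee(a-y)\bigr)=e\bigl(A\vee(a+1-y)\bigr)-y.
\]
Smaller sets inherit~\eqref{eq:tame}, because deleting a vertex from a set of size at most $|A|+1$ does not increase its deficit.

\step{Fourth Step: Positive deficits.}
Suppose that some set of size at most $|A|+a$ has positive deficit. By~\eqref{eq:tame} we can write $A=B\vee a$, and any $|A|+1$ vertices span more edges than $B\vee(a+1)$ has. So they span at least $\lambda$ cliques of size $r-2$. By~\eqref{eq:light} the ends of an edge have at most $|A|$ common neighbours. Thus the hypotheses of Proposition~\ref{p:good} hold with $c=b-1$ and $\mu=m-(a-b+1)<0$.

The expression~\eqref{eq:main-term} equals $h_r(n,e)$. So by Corollary~\ref{cor:delete} and~\eqref{eq:few} there is no good set. Let $S$ be the set provided by the proposition, and put $W=V(G)\setminus S$. Every ordering of $S$ gives equality in the corollary. Putting $u\in S$ first or last we see that
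\begin{equation}\label{eq:tight}
k_{r-1}(U)=L^A_{r-1}(U)-\delta(S)k_{r-3}(B)\qquad\text{for }U=N(u)\text{ and }U=N(u)\cap W.
\end{equation}
Hence deleting the $i$ neighbours of $u$ in $S$ from $N(u)$ destroys $i\lambda$ cliques of size $r-1$. By~\eqref{eq:light} we have $i=0$, so $S$ is independent. There are $m-\delta(S)<a$ nonadjacent pairs between $S$ and $W$, so some $v\in S$ has $N(v)=W$. Comparing~\eqref{eq:tight} for $N(u)\subseteq N(v)$ and using~\eqref{eq:light} again, we get $N(u)=W$ for all $u\in S$. Now $G$ is listed by $(**)$.

So we may assume that $\df_A(U)\le0$ whenever $|U|\le|A|+a$. Then any $|A|$ vertices span at least $\lambda$ cliques of size $r-2$, and thus
\begin{equation}\label{eq:codeg}
\text{the ends of an edge have fewer than $|A|$ common neighbours.}
\end{equation}
Any $|A|+a$ vertices span at least $e(A\vee a)$ edges, so one of them has at least $|A|$ neighbours among the others. Consequently all degrees of $G$ are less than $|A|+a$.

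\step{Fifth Step: Vanishing deficits.}
Suppose that some set $W$ with $|W|<|A|+a$ has deficit zero, and put $S=V(G)\setminus W$. Every ordering of $S$ gives equality in Corollary~\ref{cor:delete}. So~\eqref{eq:tight} holds for all $u\in S$, with $0$ in place of $\delta(S)$. Since $\df_A(W\cup\{u\})\le0$, each $u\in S$ has degree at least $|A|$. The strict part of Claim~\ref{c:lin} now shows that $N(u)$ has deficit zero as well.

We may therefore assume that $W=N(v)$ for a vertex $v$. As in the previous step we find $G=W\vee x$, where $x=|S|>b$. Counting edges gives $(x-a)(x-b)=m\le a-b$. So $x=a$ and $m=0$, and $G$ is listed by $(**)$. Hence we may assume that
\begin{equation}\label{eq:neg}
\df_A(U)<0\qquad\text{whenever }|U|<|A|+a.
\end{equation}

\step{Sixth Step: Averaging.}
Let $H=A\vee J$, where $J$ is $K_{a,b}$ with $m$ edges removed, and put $T=A\vee a$. For a vertex $v$ of $G$ or of $H$ write $y_v=|T|-\deg v$, and let $k(v)$ be the number of $r$-cliques containing $v$. The sum of the $y_v$ is the same in both graphs, and by~\eqref{eq:few} the sum of the $k(v)$ is not larger in $G$ than in $H$. In $G$ all $y_v$ are positive. This rules out $a=b$, for then the $y_v$ in $H$ would have average less than $1$.

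In $H$ all $y_v$ are nonnegative. The vertices of $J$ and those in the classes of size $a$ satisfy
\begin{equation}\label{eq:H}
k(v)\le k_{r-1}(T)-\lambda y_v.
\end{equation}
By Claim~\ref{c:lin} and~\eqref{eq:neg}, the reverse inequality holds for all vertices of $G$. It is strict for a vertex of maximum degree, since the average degree is at least $|A|$. Therefore $A$ has a class of size $a+1$.

Write $A=B\vee(a+1)$, $A'=B\vee a$, and $\sigma=k_{r-3}(B)$. Then $T=A'\vee(a+1)$ and $k_{r-2}(A')=\lambda-\sigma$. We want to apply Proposition~\ref{p:good} to $A'$, with $c=b$ and $\mu=m$. The sets $X_u$ are closed by~\eqref{eq:codeg}. As $\df_{A'}(U)=\df_A(U)+|T|-|U|$, we have $\kappa<1$ by~\eqref{eq:neg}, and all sets of size less than $|T|$ are $A'$-tame.

It remains to check that $\kappa$ exceeds $\kappa_0=m/(a+1-b)$. All vertices of $H$ satisfy
\[
k(v)\le k_{r-1}(T)-(\lambda-\sigma+\kappa_0\sigma)y_v.
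\]
Indeed, in the classes of size $a+1$ this holds with equality, and elsewhere it follows from~\eqref{eq:H}. It is strict in the larger class of $J$. If $\kappa\le\kappa_0$, then Claim~\ref{c:lin} for $A'$ gives the reverse inequality for all vertices of $G$, which is impossible.

\step{Seventh Step: The last case of equality.}
For $A'$ the expression~\eqref{eq:main-term} equals $h_r(n,e)+m\sigma$. So by Corollary~\ref{cor:delete} there is no good set. Proposition~\ref{p:good} yields $m=0$ and a closed set $S$ of size $a$ such that $\delta=\delta(S)$ satisfies $0<\delta<a-b$. Every ordering of $S$ gives equality in the corollary.

Put $W=V(G)\setminus S$. Then $e(W)=e(B\vee a\vee(b+1))-\delta$ lies in the interior of the interval of $(B,a,b+1)$, and $k_r(W)=h_r(W)$. Let $O$ be the set of vertices in $W$ that have a non-neighbour in $S$. It is nonempty by the last assertion of the proposition. By~\eqref{eq:add} and $\delta(X_u\cup S)=\delta$, every $w\in O$ satisfies
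\begin{equation}\label{eq:O}
|X_w\cap W|=b+1,
\end{equation}
that is, $w$ has exactly $|A'|$ neighbours in $W$.

If $j=r-1$, then $W$ is $K_r$-free. By Zykov's theorem each $w\in O$ then lies in at most $k_{r-2}(A')$ cliques of size $r-1$ in $W$. Since~\eqref{eq:tight} holds for $A'$ and $U=N(u)\cap W$, we obtain $k_{r-1}(W)\le L^{A'}_{r-1}(W)-\delta\sigma=h_{r-1}(W)$. So $(*)$ applies for every $j$, and $W$ is of type (I) or (II) for $(B,a,b+1)$.

In fact $W$ is of type (II). For let $W=B\vee J'$ with $J'$ triangle-free, and pick $w\in O$. As $b+1<a$, it follows from~\eqref{eq:O} that $w\in J'$. Its neighbourhood $I$ in $J'$ is an independent set of size $a$. Put $C=V(J')\setminus I$, and take a maximal matching in $C$, with $\nu$ edges say. The two ends of a matching edge have no common neighbour. So they meet at most $b$ edges inside $C$, and they miss at least $a$ edges to $I$. Thus $\delta\ge\nu(a-b)$. Hence $\nu=0$, and $C$ is independent.

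Let $C$ be the last class of $W$. By~\eqref{eq:O}, the set $O$ consists of vertices of $C$ at which no edge has been deleted in $W$. Since $\delta>0$, we have $|O|\le b$. So any two vertices of $S$ have at least $n-a-b=|A|$ common neighbours, and $S$ is independent by~\eqref{eq:codeg}. This shows that $G$ is of type (II) for the frame $(A',a,b+1)$, and the proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bol} B. Bollob\'as, \emph{On complete subgraphs of different orders}, Math. Proc. Cambridge Philos. Soc. \textbf{79} (1976), 19--24.

\bibitem{Erd} P. Erd\H os, \emph{On the graph theorem of Tur\'an} (in Hungarian), Mat. Lapok \textbf{21} (1970), 249--251.

\bibitem{Fis} D. C. Fisher, \emph{Lower bounds on the number of triangles in a graph}, J. Graph Theory \textbf{13} (1989), 505--512.

\bibitem{FR} D. C. Fisher and J. Ryan, \emph{Bounds on the number of complete subgraphs}, Discrete Math. \textbf{103} (1992), 313--320.

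\bibitem{Fro} A. Frohmader, \emph{Face vectors of flag complexes}, Israel J. Math. \textbf{164} (2008), 153--164.

\bibitem{Kee} P. Keevash, \emph{Shadows and intersections: stability and new proofs}, Adv. Math. \textbf{218} (2008), 1685--1703.

\bibitem{KLPS} J. Kim, H. Liu, O. Pikhurko, and M. Sharifzadeh, \emph{Asymptotic structure for the clique density theorem}, Discrete Anal. (2020), Paper No.~19.

\bibitem{LLZ} H. Li, H. Liu, and Y. Zhang, \emph{A higher-order clique density theorem}, arXiv:2607.06545.

\bibitem{LPS} H. Liu, O. Pikhurko, and K. Staden, \emph{The exact minimum number of triangles in graphs with given order and size}, Forum Math. Pi \textbf{8} (2020), e8.

\bibitem{LP} X. Liu and O. Pikhurko, \emph{A note on extremal constructions for the Erd\H os--Rademacher problem}, Combin. Probab. Comput. \textbf{34} (2025), 52--62.

\bibitem{LS1} L. Lov\'asz and M. Simonovits, \emph{On the number of complete subgraphs of a graph}, Proceedings of the Fifth British Combinatorial Conference (Aberdeen, 1975), Utilitas Math., Winnipeg, 1976, 431--441.

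\bibitem{LS2} L. Lov\'asz and M. Simonovits, \emph{On the number of complete subgraphs of a graph II}, Studies in Pure Mathematics, Birkh\"auser, Basel, 1983, 459--495.

\bibitem{MWZ} J. Ma, T. Wang, and T. Zhu, \emph{On clique-to-clique densities}, arXiv:2606.31967.

\bibitem{Nik} V. Nikiforov, \emph{The number of cliques in graphs of given order and size}, Trans. Amer. Math. Soc. \textbf{363} (2011), 1599--1618.

\bibitem{PR} O. Pikhurko and A. Razborov, \emph{Asymptotic structure of graphs with the minimum number of triangles}, Combin. Probab. Comput. \textbf{26} (2017), 138--160.

\bibitem{Raz} A. Razborov, \emph{On the minimal density of triangles in graphs}, Combin. Probab. Comput. \textbf{17} (2008), 603--618.

\bibitem{Rei} Chr. Reiher, \emph{The clique density theorem}, Ann. of Math. (2) \textbf{184} (2016), 683--707.

\bibitem{SS} V. T. S\'os and E. G. Straus, \emph{Extremals of functions on graphs with applications to graphs and hypergraphs}, J. Combin. Theory Ser. B \textbf{32} (1982), 246--257.

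\bibitem{Zyk} A. A. Zykov, \emph{On some properties of linear complexes} (in Russian), Mat. Sbornik N.S. \textbf{24(66)} (1949), 163--188.

\end{thebibliography}

\end{document}
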